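\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\KGL}{\mathrm{KGL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\map}{map}
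\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Absolute purity over discrete valuation rings and the Hopkins--Morel isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If $i$ is the inclusion of the closed point in the spectrum of a discrete valuation ring, then the purity map of the motivic sphere spectrum
\[ \Sigma^{-2,-1}\one\longrightarrow i^!\one \]
is an equivalence, with no prime inverted. It follows that $\MGL/(a_1,a_2,\ldots)\simeq H\Z$ over every base, and that the mod-$p$ dual motivic Steenrod algebra has the expected basis in characteristic $p$. The proof approximates the cohomology of the generic fibre by free objects, a device also used in proofs of rigidity in algebraic $K$-theory.
\end{abstract}

\section{Introduction and statement of result}

In topology, integral cohomology is the quotient of complex cobordism by a system of polynomial generators $a_1,a_2,\ldots$ of the Lazard ring. Hopkins and Morel announced the motivic analogue over fields of characteristic zero, and Hoyois proved it in the following form \cite[Theorem 7.12]{Hoy15}.

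\begin{theorem}[Hopkins, Morel, Hoyois]\label{thm:HMH}
Over a field of characteristic exponent $p$, the canonical map
\[ \MGL/(a_1,a_2,\ldots)\longrightarrow H\Z \]
is an equivalence after inverting $p$.
\end{theorem}

The obstacle to an integral statement has been the mod-$p$ motivic Steenrod algebra. It was computed by Voevodsky in characteristic zero \cite{Voe10} and by Hoyois, Kelly and {\O}stv{\ae}r in positive characteristic different from $p$ \cite{HKO}. Let $\mu$ run through the Milnor monomials $\prod_{r\ge0}\tau_r^{\epsilon_r}\prod_{r\ge1}\xi_r^{m_r}$, where $\epsilon_r\in\{0,1\}$, $|\tau_r|=(2p^r-1,p^r-1)$ and $|\xi_r|=(2p^r-2,p^r-1)$. In characteristic $p$, half of the expected answer is proved in \cite{FS}.

\begin{theorem}[Frankland, Spitzweck]\label{thm:FS}
Over a field of characteristic $p$, the map of $H\F_p$-modules
\[ \bigoplus_\mu\Sigma^{|\mu|}H\F_p\longrightarrow H\F_p\otimes H\F_p \]
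given by the Milnor monomials admits a retraction.
\end{theorem}

Their argument passes through mixed characteristic, where a second open problem appears. Let $\sO$ be a discrete valuation ring with uniformizer $\pi$, fraction field $K$ and residue field $k$, and let $i$ and $j$ be the inclusions of $\Spec k$ and $\Spec K$ in $\Spec\sO$. Pulling back the purity equivalence of the zero section of $\A^1$ along $\pi\colon\Spec\sO\to\A^1_\sO$ gives a map $\Sigma^{-2,-1}\one\to i^!\one$ in the stable motivic category $\SH(k)$. This is the fundamental class of \cite{DJK}, and D\'eglise's absolute purity conjecture \cite{Deg} predicts that it is invertible. Our main result confirms this.

\begin{theorem}\label{thm:main}
For every discrete valuation ring $\sO$, the purity map
\[ \Sigma^{-2,-1}\one\longrightarrow i^!\one \]
is an equivalence, and $i^*j_*\one\simeq\one\oplus\Sigma^{-1,-1}\one$.
\end{theorem}

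Over a general scheme, $H\Z$ denotes the pull-back of Spitzweck's spectrum over $\Z$. By \cite{Spi18} it represents Bloch--Levine motivic cohomology on smooth $\Z$-schemes, and over a field it is Voevodsky's spectrum.

\begin{corollary}\label{cor:HM}
Over every scheme, in particular over every field, the canonical map
\[ \MGL/(a_1,a_2,\ldots)\longrightarrow H\Z \]
is an equivalence. In particular, $H\Z$ is cellular.
\end{corollary}

\begin{proof}
Write $Q$ for the left-hand side. Call a motivic spectrum \emph{non-negative} if its cohomology groups of negative weight vanish on all smooth schemes, that is, if it is right orthogonal to $\Sigma^{2,1}\SH^{\mathrm{eff}}$. This holds for $H\Z$ over $\Z$, over $\Z_{(p)}$ and over fields. The cofibre of $\one\to\MGL$ lies in $\Sigma^{2,1}\SH^{\mathrm{eff}}$ \cite[\S3]{Spi10}, hence so does the cofibre of $\one\to Q$. The canonical map is thus the unique unital map $Q\to H\Z$ over $\Z$. It suffices to treat the residue fields of $\Z$ \cite[Proposition B.3]{BH}, and Theorem \ref{thm:HMH} covers $\Q$.

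Take $\sO=\Z_{(p)}$. Since $Q$ is cellular and $j_*$ preserves colimits, we have $j_*j^*Q\simeq Q\otimes j_*\one$. By Theorem \ref{thm:main}, $i^*Q$ is therefore a retract of
\[ i^*j_*j^*Q\simeq i^*j_*j^*H\Z\simeq\mathrm{cofib}(i^!H\Z\to i^*H\Z). \]
The spectrum $i^*H\Z$ is non-negative. So is $i^!H\Z$, because a smooth $\F_p$-scheme lifts Zariski locally to a smooth $\Z_{(p)}$-scheme, and $i^!H\Z$ computes motivic cohomology with supports on the lift. Hence $i^*Q$ is non-negative, so that $\one\to i^*Q$ exhibits $i^*Q$ as the zero slice of $\one$. The same holds for $\one\to i^*H\Z$ by \cite[Theorem 10.5.1]{Lev}, and the claim follows.
\end{proof}

\begin{corollary}\label{cor:steenrod}
Over a field of characteristic $p$, there is an equivalence of $H\F_p$-modules $H\F_p\otimes H\F_p\simeq\bigoplus_\mu\Sigma^{|\mu|}H\F_p$, and the map of Theorem \ref{thm:FS} is such an equivalence.
\end{corollary}

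\begin{proof}
The $H\F_p$-module $H\F_p\otimes\MGL$ is free on the monomials in classes $b_n$ of bidegree $(2n,n)$. The $a_n$ can be chosen so that the image of $a_n$ in $\F_p[b_1,b_2,\ldots]$ is zero for $n=p^r-1$, and is a unit multiple of $b_n$ modulo decomposables otherwise \cite[\S6.1]{Hoy15}. Killing the $a_n$ of the second kind leaves the free module on the monomials in the $b_{p^r-1}$. Killing $p$ and the $a_{p^r-1}$ then tensors this module with $\one\oplus\Sigma^{|\tau_r|}\one$ for every $r\ge0$. By Corollary \ref{cor:HM}, the result is $H\F_p\otimes H\F_p$.

On $q$-th slices, the map of Theorem \ref{thm:FS} is now a split monomorphism between isomorphic finite sums of shifts of $\Sigma^{0,q}H\F_p$, hence an equivalence. Its complement is therefore, for every $q$, a retract of the sum of the summands of weight at least $q$. This sum is $q$-connective for the homotopy $t$-structure, so the complement vanishes.
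\end{proof}

\begin{remark}
The absolute purity conjecture concerns all closed immersions of regular schemes. Theorem \ref{thm:main} and smooth base change give it for the special fibre of a smooth scheme over a discrete valuation ring. We do not prove it for ramified regular schemes of higher dimension.
\end{remark}

To our knowledge, absolute purity for the sphere was previously known with integral coefficients only for schemes over a field. This case and the rational version of the conjecture are in \cite{DFJK}. Theorem \ref{thm:HMH} was extended to Dedekind bases, with the residue characteristics inverted, by Spitzweck \cite{Spi18}. Steenrod operations at the characteristic were constructed by Primozic \cite{Pri} and by Annala and Elmanto \cite{AE}.

Our use of free objects follows the proofs of rigidity by Clausen, Mathew and Morrow \cite{CMM} and by Naumann and Ravi \cite{NR}. There, a functor is controlled by Kan extension from free objects and by a geometric computation over a field. One then passes between integral and rational objects by Gabber's colimit along the scaling maps $x\mapsto Nx$. Here the free objects are the pairs $\G_m^r\subset\A^r$, for which purity is known, and a similar scaling colimit appears in Proposition \ref{prop:generic}. No rigidity theorem is used.

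Several other ideas have precedents. Our approximation is modelled on the cohomology of Kato's valuative log spaces, and its fibres involve Temkin's graded reductions \cite{Tem}. The reduction to valuation rings is in the spirit of \cite{EHIK}. Proposition \ref{prop:graded} belongs to the theory of key polynomials and minimal pairs \cite{Mac,APZ}. Proposition \ref{prop:generic} is a form of Ayoub's rigid analytification \cite{Ayo}.

In Section \ref{sec:free} we construct, for every $\sO$-scheme $X$ of finite type, an approximation $\Lambda_X$ to $j_*\one$ for which purity holds by design. Section \ref{sec:special} contains the main computation, that of an open disc over an arbitrary valuation ring. Section \ref{sec:descent} deduces that $\Lambda$ commutes with smooth base change and defines a motivic spectrum over $K$. In Section \ref{sec:proof} we map the sphere to that spectrum and obtain Theorem \ref{thm:main}.

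\section{Approximation by free objects}\label{sec:free}

Fix $\sO$ throughout. For quasi-compact and quasi-separated schemes we use the following standard properties of $\SH$: localization, smooth and proper base change, purity for smooth pairs, compact generation, and continuity along cofiltered limits with affine transition maps \cite[Appendix C]{Hoy14}. On a scheme of finite Krull dimension, pull-back to the residue fields is conservative \cite[Proposition B.3]{BH}. We write $\map$ for mapping spectra, and $\one^{Z}:=q_*\one$ for a scheme $q\colon Z\to S$ over a given base.

Let $\sS$ be the category of separated $\sO$-schemes of finite type. A \emph{modification} is a proper morphism in $\sS$ which is an isomorphism over $K$. A \emph{model} of $X\in\sS$ is a modification $X'\to X$ with $X'$ flat over $\sO$. The models of $X$ form a cofiltered partially ordered set, and their dimensions are bounded. Let $\Div^+(X')$ be the monoid of effective Cartier divisors supported in the special fibre. We write $I_D=\sO(-D)$ for the fractional ideal of a divisor $D$.

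\begin{definition}
A chart $\alpha$ of $X$ consists of a model $b_\alpha\colon X_\alpha\to X$, a monoid $P_\alpha\cong\N^r$ and a homomorphism $D\colon P_\alpha\to\Div^+(X_\alpha)$. A morphism $\alpha\to\beta$ is a map of models $X_\beta\to X_\alpha$ together with a compatible homomorphism $P_\alpha\to P_\beta$.
\end{definition}

\begin{proposition}\label{prop:filtered}
The category of charts of $X$ is filtered.
\end{proposition}

\begin{proof}
The colimit of the $\Div^+(X')$ is the positive cone of a partially ordered abelian group $\Div\langle X\rangle$. This group is a lattice, because blowing up $I_D+I_{D'}$ produces an infimum of $D$ and $D'$. The positive cone of a lattice-ordered abelian group is a filtered colimit of monoids $\N^r$ \cite[Theorem 2.2]{EHS}. So the category of all maps from finitely generated free commutative monoids to the cone is filtered. Every finite diagram of such maps is defined on some model.
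\end{proof}

To a chart we attach the $X_\alpha$-schemes
\[ \T_\alpha:=\Spec\bigoplus_{m\in P_\alpha^{\mathrm{gp}}}I_{D(m)}\ \stackrel{\iota}{\longrightarrow}\ \V_\alpha:=\Spec\bigoplus_{m\in P_\alpha}I_{D(m)}. \]
Locally, $\iota$ is the inclusion $\G_m^r\subset\A^r$. The inclusions $I_{D(m)}\subset\sO_{X_\alpha}$ define a section $s\colon X_\alpha\to\V_\alpha$. We put
\[ \sL_\alpha:=s^*\iota_*\one\in\SH(X_\alpha), \]
and we denote by $\theta\colon\one^{\T_\alpha}\to\sL_\alpha$ the map given by restriction to the section.

By purity for smooth pairs, $\iota_*\one$ is a finite colimit of twists of the units of the coordinate subspaces of $\V_\alpha$. In particular, its formation commutes with arbitrary base change in $X_\alpha$, and $\sL_\alpha$ is the tensor product of the objects attached to the $r$ generators of $P_\alpha$.

\begin{definition}
For $X\in\sS$ we put $\Lambda_X:=\colim_\alpha b_{\alpha*}\sL_\alpha\in\SH(X)$.
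\end{definition}

A chart pulls back along any $g\colon Y\to X$: form the fibre product and divide out the $\pi$-torsion. The exchange transformations thus give maps $g^*\Lambda_X\to\Lambda_Y$, compatible with composition and with the evident units $\one\to\Lambda_X$.\footnote{These maps are coherent. The schemes involved form diagrams in an ordinary category. Pull-back, push-forward and fibrewise colimit are relative Kan extensions for the bicartesian fibration classified by $\SH$, and are therefore functorial.} Three properties are immediate.

\begin{itemize}
\item[($\Lambda$1)] The unit $\one\to\Lambda_X$ is an equivalence over $X_K$, because there $s$ factors through $\T_\alpha$.
\item[($\Lambda$2)] For a modification $b\colon X'\to X$ we have $\Lambda_X\simeq b_*\Lambda_{X'}$, because the charts of $X'$ are cofinal among those of $X$.
\item[($\Lambda$3)] The scheme $\Spec\sO$ has a final chart, given by $\pi$. Hence $i^*\Lambda_\sO\simeq\one^{\G_m}\simeq\one\oplus\Sigma^{-1,-1}\one$. On the fibres of the units, the map $\rho\colon\Lambda_\sO\to j_*j^*\Lambda_\sO\simeq j_*\one$ induces $i_*$ of the purity map.
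\end{itemize}

To go further we need the limit $\langle X\rangle$ of all models of $X$, a spectral locally ringed space with generic fibre $X_K$. We recall its structure, see \cite[Chapter 0, \S8.7 and Chapter II, \S3]{FK}. The points of its special fibre are the \emph{valuations of $X$}. Such a valuation $v$ consists of a point of $X_K$, with residue field $L_v$, and a valuation ring $R_v\subsetneq L_v$ which has a centre on $X$ and satisfies $R_v[1/\pi]=L_v$. If $A$ is the local ring of $\langle X\rangle$ at $v$, then $\mathfrak p=\bigcap\pi^nA$ is also an ideal of $A[1/\pi]$, and $A/\mathfrak p=R_v$. Thus the generizations of $v$ in the special fibre are its coarsenings. For affine $X$, the topology on the special fibre is generated by the sets $\{v(f_1),\ldots,v(f_r),v(\pi^N)\ge v(f_0)\}$.

We write $\kappa(v)$ for the residue field, $\Gamma_v$ for the additively written value group, and
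\[ \gr(v):=\bigoplus_{\gamma\in\Gamma_v}\{f\in L_v: v(f)\ge\gamma\}/\{f\in L_v:v(f)>\gamma\}. \]
The leading form of $f\in L_v^\times$ is denoted $\ini_v(f)\in\gr(v)$.

\begin{proposition}\label{prop:stalk}
Let $v$ be a valuation of $X$, and let $\sL_v\in\SH(R_v)$ be the colimit of the pull-backs of the $\sL_\alpha$.
\begin{itemize}
\item[i)] The restriction of $\sL_v$ to $\kappa(v)$ is $\one^{\Spec\gr(v)}$, naturally in $(X,v)$. Under this identification, $\theta$ is pull-back along the evident map $\Spec\gr(v)\to\T_\alpha$.
\item[ii)] The object $\sL_v$ is also the colimit of the objects $\sL_P\in\SH(R_v)$ attached in the same way to the submonoids $P\subset\Gamma_{v,\ge0}$ generated by finitely many linearly independent elements.
\end{itemize}
\end{proposition}

\begin{proof}
For a chart $\alpha$, let $P_0\subset P_\alpha$ be the face on which $v\circ D$ vanishes. Let $\V'\subset\V_\alpha\otimes\kappa(v)$ be the subscheme on which the coordinates indexed by $P_0$ agree with those of $s$, and let $\iota'\colon\T'\to\V'$ be the restriction of $\iota$. These schemes are functorial in $\alpha$, and there are natural maps
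\[ \sL_\alpha|_{\kappa(v)}\longrightarrow s^*\iota'_*\one\longleftarrow\one^{\T'}. \]
The first is an equivalence by smooth base change, since the coordinates of $s$ indexed by $P_0$ are non-zero. The second is an equivalence by homotopy invariance, since $s$ is the origin of $\V'$ and $\iota'_*\one$ is built from linear subspaces.

The ring of functions on $\T'$ is graded by $P_\alpha^{\mathrm{gp}}/P_0^{\mathrm{gp}}$, with one-dimensional homogeneous parts. The map $v\colon\Div\langle X\rangle\to\Gamma_v$ is a surjective map of lattices, so its kernel is generated by effective divisors. Hence the colimit of these groups is $\Gamma_v$ and the colimit of these rings is $\gr(v)$. Part i) follows by continuity.

The same computation applies, at every point of $\Spec R_v/\pi$, to the colimit over all homomorphisms $\N^r\to\Gamma_{v,\ge0}$. So the map from $\sL_v$ to that colimit is an equivalence at all points. The injective homomorphisms are cofinal, because every finite subset of the positive cone of a totally ordered abelian group lies in a submonoid of the kind considered in ii) \cite{Ell}.
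\end{proof}

\begin{proposition}\label{prop:limit}
Let $q_\lambda\colon Z_\lambda\to S$ be a cofiltered system of noetherian schemes of bounded dimension over a noetherian scheme $S$, with limit space $Z$. Let $M_\lambda\in\SH(Z_\lambda)$ be given, with coherent maps from the pull-back of each $M_\lambda$ to the later ones.
\begin{itemize}
\item[i)] For compact $c\in\SH(S)$, the spectrum $\colim_\lambda\map(q_\lambda^*c,M_\lambda)$ is that of the global sections of a hypercomplete sheaf on $Z$. Its stalk at $z$ is $\map(c|_{\sO_{Z,z}},\colim_\lambda M_\lambda|_{\sO_{Z,z}})$.
\item[ii)] If $\colim_\lambda M_\lambda|_{\kappa(z)}=0$ for all $z\in Z$, then $\colim_\lambda q_{\lambda*}M_\lambda=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Every quasi-compact open subset of $Z$ comes from some $Z_\lambda$, so the same colimit defines a presheaf on these subsets. It satisfies Mayer--Vietoris, hence is a sheaf, and continuity gives its stalks. Sheaves on a spectral space of finite Krull dimension are hypercomplete \cite[Theorem 3.12]{CM}. In ii) all stalks vanish, by conservativity of the residue fields of $\sO_{Z,z}$.
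\end{proof}

We apply this to a smooth map $g\colon Y\to X$ in $\sS$. Let $\lambda$ run through the triples consisting of a chart $\alpha$ of $X$, a chart $\beta$ of $Y$, and a morphism from the pull-back of $\alpha$ to $\beta$. This category is filtered, and its two projections are cofinal.

Fix a valuation $v$ of $X$ and a point $y$ of $Y\times_X\Spec\kappa(v)$. Let $F_\lambda$ be the base change of $Y_\beta\to X_\alpha\times_XY$ to $\kappa(y)$. The limit $F$ of the $F_\lambda$ is the space of valuations of $Y$ which restrict to $v$ and have centre $y$. Fix also a compact object $c\in\SH(\kappa(y))$. For a $\kappa(y)$-algebra $A$ and a closed subset $W\subset F$, put
\[ E(A):=\map(c|_A,\one_A),\qquad H(W):=\colim_\lambda\map(c|_{W_\lambda},\sL_\beta|_{W_\lambda}), \]
where $W_\lambda\subset F_\lambda$ is the reduced closure of the image of $W$. Their homotopy groups are denoted $E_n$ and $H_n$. The functor $E$ preserves filtered colimits.

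By Proposition \ref{prop:stalk}, a class $\xi\in H_n(W)$ has a \emph{value} $\xi_w\in E_n(\gr(w))$ at each $w\in W$, and $H(\{w\})=E(\gr(w))$ for a closed point $w$. By Proposition \ref{prop:limit}, any compatible system of closed subschemes with limit $W$ may be used to compute $H(W)$. Together with localization, this gives
\begin{align}
H(W\cup W')&\simeq H(W)\times_{H(W\cap W')}H(W'),\label{eq:MV}\\
H\Big(\bigcap_\nu W^\nu\Big)&\simeq\colim_\nu H(W^\nu)\quad\text{for cofiltered families }(W^\nu).\label{eq:cont}
\end{align}
Finally, the maps from $\sL_\alpha$ to $\sL_\beta$ induce a map
\begin{equation}\label{eq:fibre}
E(\gr(v)\otimes_{\kappa(v)}\kappa(y))\longrightarrow H(F).
\end{equation}

\begin{proposition}\label{prop:criterion}
If \eqref{eq:fibre} is an equivalence for all $v$, $y$ and $c$, then so is $g^*\Lambda_X\to\Lambda_Y$.
\end{proposition}

\begin{proof}
On $Z_\lambda=X_\alpha\times_XY$, let $M_\lambda$ be the cofibre of the map from the pull-back of $\sL_\alpha$ to the push-forward of $\sL_\beta$. By proper base change, the cofibre of $g^*\Lambda_X\to\Lambda_Y$ is the colimit of the push-forwards of the $M_\lambda$. The $M_\lambda$ vanish over $K$. The other points of $\lim Z_\lambda$ are the pairs $(v,y)$. By proper base change again, $\map(c,\colim M_\lambda|_{\kappa(y)})$ is the cofibre of \eqref{eq:fibre}. So Proposition \ref{prop:limit} ii) applies.
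\end{proof}

\section{A geometric special case}\label{sec:special}

In this section $X$ is affine, $Y=\A^1_X$ with coordinate $t$, and $y$ is a closed point of $\A^1_{\kappa(v)}$. We keep the notation $F$, $E$, $H$ and write $L=L_v$.

\begin{proposition}\label{prop:disc}
For such $Y$ and $y$, the map \eqref{eq:fibre} is an equivalence.
\end{proposition}

The space $F$ consists of the valuations $w$ on $L[t]$, possibly taking the value $\infty$, which extend $v$, have centre $y$, and in whose value group the multiples of $v(\pi)$ are cofinal. It is the closure of an open disc. The field $L$ may have higher rank and defect, so we cannot use regular models and work with the tree of balls instead.

Extend $v$ to a valuation $\bar v$ of an algebraic closure $\bar L$. Its value group $\Delta$ is divisible, non-zero and of finite rational rank, hence countable. Choose a residue class $B_0\subset\bar L$ lying over $y$. By a \emph{ball} we mean a set
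\[ B=\{a\}\cup\{b\in\bar L:\bar v(b-a)\in I\}, \]
with $a\in B_0$ and $I\subset\Delta_{>0}$ non-empty and upward closed. We call $B$ \emph{closed} if $I=\Delta_{\ge\gamma}$, \emph{open} if $I=\Delta_{>\gamma}$, and \emph{irrational} otherwise.

Let $\bar F$ be the analogue of $F$ over $\bar L$, with centre in $B_0$. By the classification of valuations on $\bar L(t)$ (see \cite{APZ}), its points are the following:
\begin{itemize}
\item for each ball $B$, the monomial valuation $w_B$ in $t-a$ for which $w_B(t-a)$ is a new element lying between $\Delta\setminus I$ and $I$;
\item for each closed ball $B$, the monomial valuation $x_B$ with $x_B(t-a)=\gamma$;
\item the \emph{leaves}, which are the limits of the maximal chains of balls, and whose graded ring is $\gr(\bar v)$.
\end{itemize}
By conjugacy of extensions, $F$ is the quotient of $\bar F$ by the group of $L$-automorphisms preserving $\bar v$ and $B_0$. Balls have finite orbits. The quotient map is closed, because it is continuous for the constructible topologies and lifts specializations. We use the same names for the images of these points in $F$.

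Since generizations are coarsenings, the irreducible components of $F$ are pairwise disjoint. We call them \emph{nodes}. For a closed ball $B$ there is the node $C_B=\overline{\{x_B\}}$. It consists of $x_B$, $w_B$, and the points $w_{B'}$ for the maximal open balls $B'\subset B$; we call the latter its \emph{inward points}. The other nodes are single points: the leaves, the \emph{root} $w_{B_0}$, and the \emph{cuts} $w_B$ with $B$ irrational. The root and each cut count as their own unique inward point.

Inclusion of balls orders the nodes into a tree whose largest element is the root. The nodes above a given one are parametrized by a closed interval in the Dedekind completion of $\Delta\cup\{\infty\}$. As $\Delta$ is countable, the cuts are dense in this interval.

For a ball $B$, let $F_B\subset F$ be the image of the closed set defined by $w(t-a)>\gamma$ for all $\gamma\in\Delta\setminus I$. For irrational $B$, the set $F^B=(F\setminus F_B)\cup\{w_B\}$ is closed as well: it is the image of the set defined by $w(t-a')<\gamma$ for all $\gamma\in I$ and all $a'$ in the orbit of $a$. So each cut divides $F$ into two closed sets meeting in that cut. Finitely many cuts divide $F$ into \emph{pieces}
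\[ W=F_B\cap F^{B_1}\cap\ldots\cap F^{B_r}. \]
Such a piece has \emph{inner cuts} $w_{B_1},\ldots,w_{B_r}$ and, unless $B=B_0$, an \emph{outer cut} $w_B$.

A \emph{neighbourhood} of a node is a piece which contains it, but not as an inner or outer cut. Distinct nodes are separated by a cut, so each node is the intersection of its neighbourhoods. Quasi-compactness of $F$ and completeness of the intervals above give two further facts.
\begin{itemize}
\item[(T1)] Given a neighbourhood of every node, there is a finite subdivision of $F$ each of whose pieces lies in one of them.
\item[(T2)] Let $Z$ be a non-empty set of nodes such that every other node has a neighbourhood disjoint from $Z$. Then $Z$ has a minimal element and a maximal element.
\end{itemize}

We next describe the graded rings. For $w\in F$, let $\bF(w)\subset\gr(w)$ be spanned by the homogeneous elements which are algebraic over $\gr(v)$. After lifting $w$ to $\bar F$, these are the ones lying in $\gr(\bar v)$. For a ball $B$, choose $a\in B$ of minimal degree over $L$. Let $h$ be its minimal polynomial, and put $\bF_B:=\gr(\bar v|_{L(a)})$.

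\begin{proposition}\label{prop:graded}
For $w\in F_B$ there is a ring homomorphism $\phi_w\colon\bF_B\to\bF(w)$ which sends $\ini(f(a))$ to $\ini_w(f)$ for every $f\in L[t]$ without a root in $B$. If $w(h)\neq\infty$, extend it to $\phi_w\colon\bF_B[T^{\pm1}]\to\gr(w)$ by $T\mapsto\ini_w(h)$. Then the following hold.
\begin{itemize}
\item[i)] For $w=w_B$, the map $\phi_w$ is an isomorphism $\bF_B[T^{\pm1}]\cong\gr(w)$. For $w=x_B$, it identifies $\gr(w)$ with the localization of $\bF_B[T]$ at all non-zero homogeneous elements, where $T$ has degree $w(h)$. In both cases $\bF_B\cong\bF(w)$.
\item[ii)] If $x$ is the generic point of a node other than the root, then $\bF(x)$ is the union of the $\phi_x(\bF_B)$ over the cuts $w_B$ strictly above that node. For a leaf, $\bF(x)=\gr(x)$.
\item[iii)] $\bF_{B_0}=\gr(v)\otimes_{\kappa(v)}\kappa(y)$.
\end{itemize}
\end{proposition}

\begin{proof}
Lift $w$ to $\bar F$ so that $w(t-a)>\gamma$ for all $\gamma\notin I$. Then $\ini_w(t-b)=\ini(a-b)$ for $b\notin B$. Hence $\ini_w(f)=\ini(f(a))$ whenever $f$ has no root in $B$. By minimality, this applies to all non-zero $f$ with $\deg f<\deg h$, and their values at $a$ exhaust $L(a)^\times$. So $\phi_w$ is just an inclusion of subrings.

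For $w=w_B$ or $x_B$, the form $\ini_w(h)$ is a non-constant polynomial in $\ini_w(t-a)$, hence transcendental over $\gr(\bar v)$. So in an expansion $f=\sum f_lh^l$ with $\deg f_l<\deg h$, the leading forms of the terms cannot cancel. This gives i).

For ii), every non-zero homogeneous element of $\bF(x)$ is a quotient of leading forms of polynomials which have no root in the ball of $x$, or which do not vanish at $x$ if $x$ is a leaf. Such polynomials also have no root in some irrational ball strictly above $x$.

For iii), every element of $B_0$ has degree at least $[\kappa(y):\kappa(v)]$, and a root of a monic lift of the minimal polynomial of $y$ attains this bound. By the fundamental inequality, $L(a)$ then has residue field $\kappa(y)$ and value group $\Gamma_v$.
\end{proof}

We call the image $G_n(w)$ of $E_n(\bF(w))\to E_n(\gr(w))$ the subgroup of \emph{constants}. For $w=w_B$ this map is split injective, by i).

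\begin{proposition}\label{prop:extension}
Let $W\subset F_B$ be closed. For every $e\in E_n(\bF_B)$ there is a class in $H_n(W)$ whose value at each $w\in W$ is $\phi_w(e)$. If $w(h)\ne\infty$ on $W$, the same holds for every $e\in E_n(\bF_B[T^{\pm1}])$.
\end{proposition}

\begin{proof}
By continuity, $e$ comes from a Laurent polynomial subring $A=\kappa'[z_1^{\pm1},\ldots,z_r^{\pm1}]$. Here $\kappa'$ is the degree-zero part of $\bF_B$, a finite extension of $\kappa(y)$, and each $z_l$ is $T$ or a homogeneous element of $\bF_B$.

Let $z$ be one of the $z_l$ or a non-zero element of $\kappa'$. There are $f_1,f_2\in\sO(Y)$, not vanishing on $W$, with $\phi_w(z)=\ini_w(f_1/f_2)$ for all $w\in W$. By quasi-compactness, $w(f_1)$ and $w(f_2)$ are smaller than $w(\pi^N)$ on $W$ for some $N$. Blow up $(f_1,\pi^N)$ and $(f_2,\pi^N)$, and include the resulting divisors in the chart $\beta$. For large $\lambda$, the sections $f_1$ and $f_2$ trivialize these two ideals along $W_\lambda$. So $f_1/f_2$ defines a unit on $\T_\beta|_{W_\lambda}$, and we use these units for the $z_l$.

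If $z\in\kappa'$, then $w(f_1)=w(f_2)$ on $W$. After blowing up $(f_1,f_2,\pi^N)$, the quotient $f_1/f_2$ is therefore a function on $W_\lambda$. The relations among a finite set of generators of $\kappa'$ hold for these functions, because $W_\lambda$ is reduced and $W$ is dense in it.

We obtain a map $\T_\beta|_{W_\lambda}\to\Spec A$. Pull back $e$ and apply $\theta$. The resulting class has the required values by Proposition \ref{prop:stalk} i).
\end{proof}

\begin{proposition}\label{prop:line}
Let $B$ be a closed ball and $x=x_B$. The value at $x$ gives an equivalence $H(C_B)\simeq E(\gr(x))$, and the values at the inward points $u$ give an exact sequence
\[ 0\longrightarrow G_n(x)\longrightarrow H_n(C_B)\longrightarrow\bigoplus_u E_n(\gr(u))/G_n(u)\longrightarrow0. \]
\end{proposition}

\begin{proof}
Give $T$ the degree $x(h)$, which is torsion modulo the degrees of $\bF_B$. The degree-zero part of $\bF_B[T^{\pm1}]$ is then $\kappa'[z^{\pm1}]$, where $z$ is a positive power of $T$ times a homogeneous element of $\bF_B$. Thus $\kappa(x)=\kappa'(z)$, and $C_B$ is the Riemann--Zariski space $\PP^1_{\kappa'}$ of this field. The point $z=\infty$ is $w_B$. The point $z=0$ is the inward point $u_0$ whose ball contains $a$.

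Let $w$ be a closed point of $C_B$. Its local ring $O$ is a discrete valuation ring and a quotient of $R_w$; let $\eta$ be the inclusion of its generic point. The kernel of $\Gamma_w\to\Gamma_x$ is generated by the least positive element $\varepsilon$ of $\Gamma_w$. In Proposition \ref{prop:stalk} ii) we may restrict to monoids $P$ containing $\varepsilon$. Then $\varepsilon$ is one of the generators of $P$, and the sections attached to the other generators vanish on $O$. Hence $\sL_P|_O$ is the tensor product of $\sL_{\N\varepsilon}|_O$ with a finite sum of spheres.

Moreover, $\sL_{\N\varepsilon}|_O\simeq\eta_*\one$. This is purity over a field: a uniformizer of $O$ defines a map to the affine line over the prime field which is a cofiltered limit of smooth affine maps, so smooth base change and continuity apply. It follows that $\sL_w|_O\simeq\eta_*\eta^*(\sL_w|_O)$. The sheaf on $C_B$ provided by Proposition \ref{prop:limit} i) is therefore constant with value $E(\gr(x))$. This proves the first claim.

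Now let $u\ne u_0$ be an inward point, with local ring $O$, and put
\[ A_u:=\bF_B[T^{\pm1}]\otimes_{\kappa'[z^{\pm1}]}O. \]
Since $z$ is a unit at $u$, the values $u(fh^l)$, for non-zero $f$ with $\deg f<\deg h$ and $l\in\Z$, form the subgroup $\Gamma'=\Gamma_u\cap\Delta$. This subgroup maps isomorphically onto $\Gamma_x$. So $\Spec A_u$ is the restriction to $O$ of $\Spec\bigoplus_{\gamma\in\Gamma'}I_\gamma$. Its generic fibre is $\Spec\gr(x)$, and its closed fibre is $\Spec\bF(u)$.

The maps $\theta$ induce a map $\one^{\Spec A_u}\to\sL_u|_O$, which is an equivalence at the generic point. Its cofibre is thus supported at the closed point, and the value at $u$ induces an equivalence
\[ \mathrm{cofib}\big(E(A_u)\to E(\gr(x))\big)\simeq\mathrm{cofib}\big(E(\bF(u))\to E(\gr(u))\big). \]
By Zariski descent on $\Spec\kappa'[z^{\pm1}]$, the direct sum of the left-hand sides over all $u\ne u_0$ is the cofibre of $E(\bF_B[T^{\pm1}])\to E(\gr(x))$.

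By Proposition \ref{prop:extension} for $W=C_B$, the composite of this last map with the value at $u_0$ is induced by $\phi_{u_0}$ on homotopy groups. Since $a$ also has minimal degree in the ball of $u_0$, the map $\phi_{u_0}$ is an isomorphism and carries $\bF_B$ onto $\bF(u_0)$. So we obtain a short exact sequence
\[ 0\longrightarrow E_n(\bF_B[T^{\pm1}])\longrightarrow H_n(C_B)\longrightarrow\bigoplus_{u\neq u_0}E_n(\gr(u))/G_n(u)\longrightarrow0, \]
split by the value at $u_0$. The second claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:disc}]
For a node $x$, we write $\xi_x$ for the value of a class $\xi$ at its generic point. By Proposition \ref{prop:line}, this value determines the restriction of $\xi$ to the node. By \eqref{eq:cont}, two classes with the same value at $x$ therefore agree on a neighbourhood of $x$. We record two local statements.

\begin{itemize}
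\item[(L1)] Suppose that $\xi_x$ is constant. Then there are a ball $B$ and an element $e\in E_n(\bF_B)$ such that $\xi_w=\phi_w(e)$ for all $w$ in a neighbourhood of $x$ contained in $F_B$. This follows from Propositions \ref{prop:graded} and \ref{prop:extension}.

\item[(L2)] Let $u=w_B$ be an inward point of some node, so that $B$ is open or irrational. Consider the irrational balls $B'\subsetneq B$ containing all roots of $h$ in $B$. They form a chain with union $B$, and we say that the cuts $w'=w_{B'}$ lie \emph{just below} $u$. As $a\in B'$, the map $\phi_{w'}$ is an isomorphism $\gr(u)\cong\gr(w')$ which identifies the constants. The closed sets $F_B\cap F^{B'}$ contain no zero of $h$, and their intersection is $\{u\}$. So every $e\in E_n(\gr(u))$ extends to each of them, with values $\phi_w(e)$. By \eqref{eq:cont}, any class $\xi$ defined on one of them satisfies $\xi_{w'}=\phi_{w'}(\xi_u)$ for all $w'$ close enough to $u$.
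\end{itemize}

The map \eqref{eq:fibre} is injective on homotopy groups, as one sees by evaluating at the root. To prove surjectivity, let $\xi\in H_n(F)$.

\emph{Step 1: $\xi_x$ is constant for every node $x$.} Otherwise, by (L1) and (T2), there is a minimal node $x$ where this fails. It is not a leaf. It has an inward point $u$ for which $\xi_u$ is not constant; for $x=C_B$ this is Proposition \ref{prop:line}. By (L2), the value of $\xi$ at some cut just below $u$ is not constant. This contradicts minimality.

\emph{Step 2: after subtracting an element of the image of \eqref{eq:fibre}, all $\xi_x$ vanish.} By Step 1 and Proposition \ref{prop:graded} iii), we can arrange that $\xi$ vanishes at the root. If it does not vanish at every node, (T2) gives a maximal node $x$ with $\xi_x\ne0$. Choose $B$ and $e$ as in (L1), and a cut $w_{B'}$ strictly above $x$ in the given neighbourhood. The value of $\xi$ at this cut is zero, so $e$ maps to zero in $E_n(\bF_{B'})$. As $\phi_x$ factors through $\bF_{B'}$, we get $\xi_x=0$, a contradiction.

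\emph{Step 3: reduction to boundary maps.} For a cut $w=w_B$, let
\[ \delta_w\colon E_{n+1}(\gr(w))\longrightarrow H_n(F) \]
be the boundary map of \eqref{eq:MV} for $F=F_B\cup F^B$. A subdivision by a finite set $\Sigma$ of cuts gives a fibre sequence
\[ H(F)\longrightarrow\bigoplus_{\text{pieces }W}H(W)\longrightarrow\bigoplus_{w\in\Sigma}E(\gr(w)) \]
with boundary map $\sum\delta_w$. By Step 2 and (T1), $\xi$ vanishes on the pieces of some subdivision. So it remains to show that all $\delta_w$ are zero.

The same sequence gives a relation. Let $W$ be a piece with inner cuts $w_1,\ldots,w_r$ and outer cut $w^+$, and let $\zeta\in H_{n+1}(W)$. Then
\begin{equation}\label{eq:relation}
\sum_{l=1}^r\delta_{w_l}(\zeta_{w_l})=\delta_{w^+}(\zeta_{w^+}),
\end{equation}
where the right-hand side is zero if $W$ contains the root. Taking $W=F_B$ and using Proposition \ref{prop:extension}, we see that every $\delta_w$ kills the constants.

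\emph{Step 4: $\delta_w=0$.} Let $\omega$ be in the image of $\delta_w$. Let $J$ be the set of cuts $w'\ge w$ such that $\omega$ lies in the image of $\delta_{w'}$, and let the node $x$ be the supremum of $J$. If $x\in J$, put $u=x$. Otherwise let $u$ be the inward point of $x$ which $J$ approaches from below. In both cases, (L2) and \eqref{eq:relation} provide $e\in E_{n+1}(\gr(u))$ with
\[ \omega=\delta_{w'}(\phi_{w'}(e))\quad\text{for all cuts $w'$ just below $u$.} \]

Choose $\zeta\in H_{n+1}(x)$ whose value at $u$ is $e$ modulo constants, and whose values at all other inward points are constant. For $x=C_B$ this is possible by Proposition \ref{prop:line}, and otherwise we take $\zeta=e$. By \eqref{eq:cont}, $\zeta$ extends to a neighbourhood $W$ of $x$.

Shrink $W$ so that its inner cuts $w_1,\ldots,w_r$ lie just below distinct inward points $u_1=u,u_2,\ldots,u_r$ of $x$, and so close to them that $\zeta_{w_l}=\phi_{w_l}(\zeta_{u_l})$. Since the constants are killed, the left-hand side of \eqref{eq:relation} is $\omega$. If $W$ had an outer cut, that cut would belong to $J$ and lie strictly above $x$, which is impossible. So $W$ contains the root, and $\omega=0$.
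\end{proof}

\section{Base change, descent and scaling}\label{sec:descent}

\subsection{Base change}

\begin{proposition}\label{prop:basechange}
For every smooth map $g\colon Y\to X$ in $\sS$, the map $g^*\Lambda_X\to\Lambda_Y$ is an equivalence.
\end{proposition}

\begin{proof}
We use Proposition \ref{prop:criterion}. Suppose that the local ring of $Y\times_X\Spec R_v$ at $y$ is a valuation ring with value group $\Gamma_v$. Then $F$ is a single point $w$, and $\gr(w)=\gr(v)\otimes\kappa(y)$. So \eqref{eq:fibre} is an equivalence. This covers all \'etale maps $g$ \cite[Tag 0ASJ]{Stacks}.

The claim is therefore Zariski local on $X$ and $Y$, and it is stable under composition. It remains to treat $Y=\A^1_X$ with $X$ affine. At the generic point of $\A^1_{\kappa(v)}$, the local ring is that of the Gauss valuation, and the previous argument applies. At the closed points we use Proposition \ref{prop:disc}.
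\end{proof}

\subsection{Descent}

Define presheaves of spectra on $\sS$ by
\[ M_n(X):=\map(\one_X,\Sigma^{2n,n}\Lambda_X)\qquad(n\ge0). \]
By Proposition \ref{prop:basechange}, their restrictions to smooth $X$-schemes are represented by $\Lambda_X$. So the $M_n$ are $\A^1$-invariant Nisnevich sheaves, with natural equivalences
\begin{equation}\label{eq:bonding}
M_n(X)\simeq\mathrm{fib}\big(M_{n+1}(X\times\PP^1)\stackrel{\infty^*}{\longrightarrow}M_{n+1}(X)\big).
\end{equation}
By ($\Lambda$2) they invert modifications, and the \v Cech nerve of a modification consists of modifications. Hence the $M_n$ are sheaves for the topology $\tau$ generated by Nisnevich covers and modifications.

For a separated smooth $K$-scheme $U$ of finite type, let $h_U$ be the presheaf $X\mapsto\Hom_K(X_K,U)$ on $\sS$.

\begin{proposition}\label{prop:covers}
If $\{U_l\to U\}$ is a Nisnevich cover, then $\coprod h_{U_l}\to h_U$ is $\tau$-locally surjective.
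\end{proposition}

\begin{proof}
Let $X_K\to U$ be given, and let $A$ be the henselization of the local ring of $\langle X\rangle$ at a point $z$. We claim that $A[1/\pi]$ is a henselian local ring. This is clear for $z\in X_K$. If $z$ is a valuation $v$, then $\mathfrak pA$ is an ideal of both $A$ and $A[1/\pi]$, and $A[1/\pi]/\mathfrak pA$ is the fraction field of the henselization of $R_v$. The pair $(A,\mathfrak pA)$ is henselian, and this property depends only on the ideal as a non-unital ring \cite[Corollary 1]{Gab}. The claim follows.

So $\Spec A[1/\pi]\to U$ lifts to some $U_l$. Spreading out, we find a model $X'$ and an affine \'etale $X'$-scheme $X''$ such that $X''_K\to U$ lifts to $U_l$ and $\Spec\kappa(z)\to X'$ lifts to $X''$. After refining $X'$, the map $X''\to X'$ has a section over a locally closed subscheme containing the image of $z$. By compactness of the constructible topology, finitely many such subschemes cover $\langle X\rangle$, and hence cover a sufficiently fine model. The corresponding \'etale schemes then pull back to a Nisnevich cover of that model.
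\end{proof}

\subsection{Scaling}

Extend $M_n$ to presheaves on $\sS$ by sending colimits to limits. Homotopy invariance and \eqref{eq:bonding} then hold with any presheaf in place of $X$. Put
\[ \widetilde M_n(U):=M_n(h_U). \]

\begin{proposition}\label{prop:generic}
The $\widetilde M_n$ form a motivic spectrum $\widetilde M\in\SH(K)$. The tautological maps $X\to h_{X_K}$ induce a map $\sigma\colon j_*\widetilde M\to\Lambda_\sO$ in $\SH(\sO)$, and $\map(\one,\sigma)$ is an equivalence.
\end{proposition}

\begin{proof}
The functor $U\mapsto h_U$ preserves products and fibre products of schemes. By Proposition \ref{prop:covers} it preserves covers. So the $\widetilde M_n$ are Nisnevich sheaves.

For $X\in\sS$ we have $\sO(X_K)=\sO(X)[1/\pi]$. This is the scaling colimit
\[ h_{\A^1_K}\cong\colim\big(\A^1_\sO\stackrel{\pi}{\longrightarrow}\A^1_\sO\stackrel{\pi}{\longrightarrow}\cdots\big). \]
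It gives
\[ \widetilde M_n(U\times\A^1)\simeq\lim M_n(h_U\times\A^1)\simeq\widetilde M_n(U). \]

Next, $\PP^1_\sO\to h_{\PP^1_K}$ is an isomorphism after $\tau$-sheafification. Indeed, a map $X_K\to\PP^1$ extends to the closure of its graph, which is a model of $X$. Two maps $X\to\PP^1$ which agree on $X_K$ agree on every model. Hence \eqref{eq:bonding} provides equivalences $\widetilde M_n\simeq\Omega_{\PP^1}\widetilde M_{n+1}$, and these define $\widetilde M$.

For smooth $X\in\sS$, the maps $\widetilde M_n(X_K)\to M_n(X)$ respect these equivalences by construction, and they define $\sigma$. For $X=\Spec\sO$ they are equivalences, because $X$ and $h_{\Spec K}$ are both the final presheaf.
\end{proof}

\section{The proof of the main result}\label{sec:proof}

We can now prove Theorem \ref{thm:main}, whose statement we recall.

\begin{theorem}
For every discrete valuation ring $\sO$, the purity map
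\[ \Sigma^{-2,-1}\one\longrightarrow i^!\one \]
is an equivalence, and $i^*j_*\one\simeq\one\oplus\Sigma^{-1,-1}\one$.
\end{theorem}

\begin{proof}
By ($\Lambda$3), the first assertion says that $\rho\colon\Lambda_\sO\to j_*\one$ is an equivalence, and it implies the second. The first assertion is known if $\sO$ contains a field \cite[Appendix C]{DFJK}, so we may assume that $k$ has positive characteristic.

By Proposition \ref{prop:generic}, the unit $\one\to\Lambda_\sO$ lifts along $\sigma$ to a map $\one\to j_*\widetilde M$. Let $e\colon\one_K\to\widetilde M$ be its adjoint, and consider
\begin{equation}\label{eq:retract}
j_*\one\stackrel{j_*e}{\longrightarrow}j_*\widetilde M\stackrel{\sigma}{\longrightarrow}\Lambda_\sO\stackrel{\rho}{\longrightarrow}j_*\one.
\end{equation}
These are maps under $\one$. Since $j_*$ is fully faithful, an endomorphism of $j_*\one$ is determined by its composite with the unit $\one\to j_*\one$. So the composite \eqref{eq:retract} is the identity. Passing to the fibres of the units and using ($\Lambda$3), we find that
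\begin{equation}\label{eq:split}
\text{the purity map $\Sigma^{-2,-1}\one\to i^!\one$ admits a section.}
\end{equation}

By \eqref{eq:split}, $i^!\one$ is the summand of $\Sigma^{-2,-1}\one$ cut out by an idempotent of $\pi_0\map(\one_k,\one_k)$. By Morel's theorem, this ring is the Grothendieck--Witt ring $\mathrm{GW}(k)$; see \cite[Theorem 10.12]{BH} for arbitrary fields. As $k$ is not formally real, the kernel of the rank map $\mathrm{GW}(k)\to\Z$ is a nil ideal. The idempotent is therefore $0$ or $1$.

It remains to exclude $i^!\one=0$. The spectrum $\KGL$ is cellular \cite{DI} and $i^!$ preserves colimits, so $i^!\KGL\simeq i^*\KGL\otimes i^!\one$. By Quillen's localization sequence,
\[ \pi_0\map(\one,i^!\KGL)\cong K_0(k)\cong\Z. \]
So $i^!\one\ne0$, the idempotent is $1$, and the purity map is an equivalence.
\end{proof}

\end{document}
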